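# On heights of points of orthogonal Shimura varieties and their intersections with special divisors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the height of an $S$-integral point of an orthogonal Shimura variety by its finite intersection number with finitely many special divisors. The dimension and the totally real ground field are arbitrary, and the dependence on the field of the point and on $S$ is explicit. In particular, an effective form of Siegel's theorem holds on the complement of these divisors. Over $\mathbb Q$, the norms of the required divisors are bounded in terms of the dimension alone. This gives a height bound for K3 surfaces whose reductions acquire no divisor class of small norm. The proof applies linear forms in logarithms to quotients of Borcherds products by their mirror images.

## 1. Introduction

Let $L$ be an integral quadratic lattice over a totally real field $F$, of signature $(n,2)$ at one real place and positive definite at the others, with $n\ge1$. Let $X$ be an associated connected Shimura variety of torsion-free level. For $M>0$, let $Z_M\subset X$ be the union of the special divisors of the vectors $x\in L^*$ with $\operatorname{tr}_{F/\mathbb Q}Q(x)\le M$.

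Fix integral models. An $S$-integral point $P\notin Z_M$ over a number field $K$ has a height $h(P)$. It also has an intersection number $i_S(P)$ with $Z_M$, taken over the primes outside $S$. We compare these two quantities, for three reasons.

1. Kudla's program [Ku, BZ] studies the local terms in the height pairing with special divisors. Borcherds products [Bo1] relate these pairings to heights for the Hodge bundle [Hö, HM]. For special cycles, the local terms are governed by Whittaker functions. For an arbitrary point there is no such formula, and a priori the whole height could come from the places in $S$.
2. If $P$ is the period point of a K3 surface, then $i_S(P)$ counts, with multiplicities, primes at which the Picard group acquires a class of small norm.
3. The points with $i_S(P)=0$ are the $S$-integral points of $X\setminus Z_M$. Finiteness theorems for integral points on Shimura varieties follow from Faltings' work [Fa, An, Ul], but they give no bound for the height.

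Let $\Delta_K$ be the discriminant of $K$. Let $s$ be the number of places in $S$, including all Archimedean ones, and let $N_S$ be the product of the norms of the finite places in $S$. Put
$$B(K,S):=(2s)^s\,|\Delta_K|\,N_S .$$

**Theorem 1.1.** *There is an $M$, depending only on $L$, with the following property. For every model of $(X,Z_M)$ there is a constant $C$ such that*
$$h(P)\le B(K,S)^C\,\bigl(1+i_S(P)\bigr)\tag{1}$$
*for all $K$ and $S$ and all $S$-integral points $P\notin Z_M$. In particular, the $S$-integral points of $X\setminus Z_M$ have height at most $B(K,S)^C$.*

If $F\ne\mathbb Q$, then $X$ is projective. With a proper model, (1) then applies to every algebraic point outside $Z_M$.

**Theorem 1.2.** *If $F=\mathbb Q$, then $M$ can be chosen to depend only on $n$.*

The constant $C$ is determined by finitely many algebraic relations among functions on coverings of $X$, by the model, and by the constants of Baker's theory. We do not compute it, and we give an explicit $M$ only in section 8. Nor do we bound $i_S(P)$. The effective Shafarevich conjecture for K3 surfaces is therefore reduced to such a bound, but is not proved here.

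For modular curves, height bounds for integral points come from modular units [KL, Bi]. In higher dimension, they are known for moduli of hyperelliptic curves [vK], and for Hilbert moduli schemes over $\mathbb Q$ by another method [vKK]. Levin [Le] and Le Fourn [LF] extended Baker's method to higher-dimensional varieties, in general under a restriction on the size of $S$. Inequalities of the shape (1) for values of polynomials are studied in [BEG]. The complementary problem, with $P$ fixed and $M\to\infty$, is treated in [SSTT].

Baker's method controls only the distance from a point to a level set of a unit. A supply of Borcherds products is therefore not enough: we need some that are constant along a given special divisor. If $s_x$ is the reflection in $x$, then $\Psi/(\Psi\circ s_x)$ is equal to $1$ along the divisor of $x$. The model for this construction is the quotient $(a-c)/(b-c)$ in the classical treatment of discriminant equations by Győry.

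In section 3, we construct Borcherds products whose divisor is confined to one congruence class and which have a zero or pole on a given analytic disc. The construction compares the weight of the generating series of special divisors with the weights of certain theta series. For other results on prescribed divisors, see [Br].

In section 4, we show that finitely many reflection quotients suffice at all points of the Baily–Borel compactification. Theorem 1.1 follows in section 5.

Section 6 proves Theorem 1.2 by embedding all lattices of a given rank into one unimodular lattice, as in She's work [Sh].

Section 7 contains the application to K3 surfaces. In section 8, we show that $M=9$ suffices for K3 surfaces of large degree, outside a proper closed subset of the moduli space. The appendix collects the Diophantine input.

## 2. Notation and basic definitions

**2.1.** We regard $F$ as a subfield of $\mathbb R$ through the indefinite place, and denote its ring of integers by $\mathcal O$. Put $V=L\otimes_{\mathcal O}F$ and $\langle x,y\rangle=Q(x+y)-Q(x)-Q(y)$. We assume $Q(L)\subset\mathcal O$, and write $L^*$ for the dual lattice. Let $\mathbb D$ be one of the two components of
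$$\{z\in\mathbb P(V\otimes_F\mathbb C)\mid \langle z,z\rangle=0,\ \langle z,\bar z\rangle<0\}.$$

For $0\ne x\in V$, put $\mathbb D_x=\{z\in\mathbb D\mid\langle x,z\rangle=0\}$. This set is nonempty exactly when $Q(x)$ is totally positive. It is then a smooth irreducible hypersurface which determines the line $Fx$. In that case the reflection
$$s_x(y)=y-\frac{\langle y,x\rangle}{Q(x)}\,x$$
preserves $\mathbb D$ and fixes $\mathbb D_x$ pointwise.

**2.2.** A **level** is a torsion-free congruence subgroup $\Gamma$ of the stabilizer of $\mathbb D$ in $\mathrm{SO}(L)$. Put $X=X_\Gamma=\Gamma\backslash\mathbb D$. Let $\omega$ be its tautological line bundle, and let $X^*$ be its Baily–Borel compactification, a normal projective variety. The images of the $\mathbb D_x$ are the **special divisors**. Vectors of $L^*$ of a given nonzero norm form finitely many $\Gamma$-orbits, so $Z_M$ has finitely many components.

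The varieties $X$ and $X^*$ and the special divisors are defined over $\overline{\mathbb Q}\subset\mathbb C$. So are the étale coverings between levels and the morphisms induced by isometric embeddings of quadratic spaces. These morphisms extend to finite morphisms of the compactifications [BB, Pi].

We let $h\ge1$ be a Weil height for an ample line bundle on $X^*$. Another choice, or the pullback of such a height under a finite morphism, differs from $h$ by a bounded factor.

**2.3.** Assume $n\ge3$. Write $X^*=\Gamma\backslash\mathbb D^*$, where $\mathbb D^*$ is the union of $\mathbb D$ and its rational boundary components. These correspond to the nonzero isotropic subspaces $I\subset V$. To $p\in\mathbb D^*$ we attach the proper subspace
$$V_p:=\begin{cases}\{x\in V\mid\langle x,p\rangle=0\}&\text{if }p\in\mathbb D,\\ I^\perp&\text{if $p$ lies on the component of $I$.}\end{cases}$$

The boundary components of $\mathbb D_x$ correspond to the isotropic subspaces of $x^\perp$. Hence every point in the closure of the image of $\mathbb D_x$ in $X^*$ has a representative $p$ with $x\in V_p$.

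The boundary has codimension at least two. So a meromorphic function on $X$ is rational on $X^*$, and it is regular outside the closure of its polar divisor.

**Definition 2.4.** Let $Z\subset X$ be closed. A **model** of $(X,Z)$ consists of

- a scheme $\mathcal Y$ of finite type over the integers of a number field $k\subset\overline{\mathbb Q}$,
- a morphism $\phi:\mathcal Y_{\overline{\mathbb Q}}\to X$,
- a closed subscheme $\mathcal Z\subset\mathcal Y$ with $\phi^{-1}(Z)\subset\mathcal Z_{\overline{\mathbb Q}}$ as sets.

A **point** of the model is a $P\in\mathcal Y(\mathcal O_{K,S})$, with $k\subset K\subset\overline{\mathbb Q}$, whose generic point is not in $\mathcal Z$. If $\mathfrak a\subset\mathcal O_{K,S}$ is the ideal of $P^{-1}(\mathcal Z)$, we put
$$h(P):=h(\phi(P)),\qquad i_S(P):=\frac{\log\#(\mathcal O_{K,S}/\mathfrak a)}{[K:\mathbb Q]}.$$

We say that **the height inequality holds for $(X,Z)$ on a subset** $W\subset X$ if every model admits a constant $C$ such that (1) holds for all its points with $\phi(P)\in W$.

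An integral model of $X$ in the usual sense, together with the closure of $Z$, is an example. Allowing arbitrary $\phi$ makes the notion stable under pullback.

**Lemma 2.5.**

1. *The height inequality holds on $W$ if $W$ is finite or contained in $Z$. It is preserved by finite unions of sets $W$ and by enlarging $Z$.*
2. *Let $\pi:X'\to X$ be a covering between levels. If the inequality holds for $(X',\pi^{-1}Z)$ on $W'$, then it holds for $(X,Z)$ on $\pi(W')$.*
3. *Let $f:X\to X_1$ be one of the morphisms of 2.2, with $f^{-1}(Z_1)\subset Z$. If the inequality holds for $(X_1,Z_1)$ on $W_1$, then it holds for $(X,Z)$ on $f^{-1}(W_1)$.*

*Proof.* Part 1 is clear, and part 2 follows from Lemma A.3. For part 3, compose $\phi$ with $f$ and use the comparison of heights in 2.2. ∎

In particular, whether Theorem 1.1 holds for a given $M$ does not depend on the level.

## 3. Borcherds products with prescribed support

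In sections 3 and 4 we assume $n\ge3$.

**3.1.** A **unit** is a nonzero meromorphic function on $\mathbb D$ which is invariant under some level and whose divisor is a sum of hypersurfaces $\mathbb D_x$. For $F=\mathbb Q$, suitable powers of Borcherds products of weight zero are examples.

Let $\kappa\subset L$ be a coset of a sublattice of finite index, and let $\Gamma$ be a level stabilizing $\kappa$. For totally positive $m$, let $Z(m,\kappa)$ be the divisor on $X_\Gamma$ whose pullback to $\mathbb D$ is
$$\sum_{x\in\kappa,\ Q(x)=m}\mathbb D_x .$$

**Theorem 3.2** (Borcherds and McGraw for $F=\mathbb Q$ [Bo2, McG]; Yuan–Zhang–Zhang [YZZ]). *For every homomorphism $\lambda:\operatorname{Pic}(X_\Gamma)\to\mathbb C$, the series*
$$-1_\kappa(0)\,\lambda(\omega)+\sum_{m}\lambda\bigl(Z(m,\kappa)\bigr)\,q^m$$
*is a holomorphic Hilbert modular form of parallel weight $1+\frac n2$ for a congruence subgroup.*

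The theorem of [YZZ] is stated for $\mathrm{GSpin}(V)$. A component of such a Shimura variety covers $X_\Gamma$, and pullback to it is injective on $\operatorname{Pic}\otimes\mathbb Q$. This gives the form above.

**3.3.** Let $\mathcal R\subset L$ be a finite union of $\Gamma$-orbits of vectors of totally positive norm. Let $Z(\mathcal R)\subset X$ be the union of their special divisors. We say that $\mathcal R$ **supports $\omega$** if some $\omega^k$ with $k>0$ has a rational section $\Phi$ whose divisor is contained in $Z(\mathcal R)$.

Such a set exists. Otherwise some $\lambda$ would vanish on all $Z(m,L)$ but not on $\omega$, and Theorem 3.2 would give a nonzero constant modular form of positive weight.

After replacing $\Phi$ by a power, the sections of $\omega^k$ embed $X^*$ into projective space. Choose a basis $f_0,\dots,f_r$, defined over $\overline{\mathbb Q}$, of the space of functions $f$ with $\operatorname{div}f+\operatorname{div}\Phi\ge0$. The $f_j$ are regular and have no common zero on $X\setminus Z(\mathcal R)$. There we may take
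$$h(P)=1+h\bigl(f_0(P):\dots:f_r(P)\bigr).\tag{2}$$

We call a holomorphic map $c$ from a disc to $\mathbb D$ **generic** if it is nonconstant and its image lies in no $\mathbb D_x$.

**Lemma 3.4.** *Let $c$ be a generic disc and $t$ a point of its domain. Suppose that $0\notin\kappa$ and that $\kappa$ meets $V_{c(t)}$. Then there is a unit $\Psi$, whose divisor involves only the $\mathbb D_y$ with $y\in\kappa$, such that $\Psi\circ c$ has a zero or a pole at $t$.*

*Proof.* Lift $c$ to $V\otimes_F\mathbb C$ near $t$. For $y\in L$, let $\nu(y)$ be the order of vanishing of $\langle y,c\rangle$ at $t$. The sets
$$L_j=\{y\in L\mid\nu(y)\ge j\},\qquad j\ge1,$$
form a decreasing chain of saturated $\mathcal O$-submodules. Their intersection is zero because $c$ is generic, so $L_j=0$ for large $j$. Each $L_j$ is orthogonal to a negative plane in $V\otimes_F\mathbb R$. It is therefore totally positive definite, of rank at most $n$.

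Let $a(m)$ be the order at $t$ of the pullback of $Z(m,\kappa)$. Then
$$\sum_m a(m)\,q^m=\sum_{j\ge1}\ \sum_{y\in\kappa\cap L_j}q^{Q(y)} .$$
The right side is a finite sum of theta series of weights at most $\frac n2$. It is nonzero, because its terms are nonnegative and $\kappa\cap L_1\neq\emptyset$. Nonzero modular forms of distinct weights are linearly independent. So this series is not a modular form of weight $1+\frac n2$.

By Theorem 3.2, no linear form on $\operatorname{Pic}(X_\Gamma)\otimes\mathbb Q$ takes the values $a(m)$ on the classes $Z(m,\kappa)$. Hence there is a finite relation $\sum b_mZ(m,\kappa)=0$ in this space with $\sum b_ma(m)\ne0$. A positive multiple of $\sum b_mZ(m,\kappa)$ is the divisor of the required $\Psi$. ∎

## 4. Reflection quotients

Fix $\Gamma$ and a set $\mathcal R$ that supports $\omega$.

**Definition 4.1.** Let $x\in\mathcal R$, and let $\Psi$ be a unit with neither a zero nor a pole along $\mathbb D_x$. The associated **reflection quotient** is
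$$u_{\Psi,x}:=\frac{\Psi}{\Psi\circ s_x}.$$

**Lemma 4.2.** *A reflection quotient $u_{\Psi,x}$ is a unit, restricts to $1$ on $\mathbb D_x$, and is defined over $\overline{\mathbb Q}$. For fixed $\Psi$, only finitely many such functions occur as $x$ runs through $\mathcal R$.*

*Proof.* Let $\Psi$ be invariant under the level $\Gamma_1$. Then $\Psi\circ s_x$ is invariant under $s_x\Gamma_1s_x$, which contains a level. So $u_{\Psi,x}$ is a unit. It is $1$ on $\mathbb D_x$ because $s_x$ fixes $\mathbb D_x$ pointwise.

Its divisor is defined over $\overline{\mathbb Q}$, so it is a constant multiple of a function defined over $\overline{\mathbb Q}$. Its value along $\mathbb D_x$ shows that the constant is algebraic.

Suppose that $x,x'\in\mathcal R$ have the same norm and are congruent modulo a sufficiently divisible integer. Then $s_xs_{x'}-1=s_x(s_{x'}-s_x)$ is divisible in $\operatorname{End}(L)$ by any prescribed integer. Hence $s_xs_{x'}\in\Gamma_1$ and $\Psi\circ s_x=\Psi\circ s_{x'}$. Only finitely many norms occur in $\mathcal R$, so the last assertion follows. ∎

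**Definition 4.3.** A finite set $\mathcal U$ of nonconstant reflection quotients is **complete** if it has the following property. For each $x\in\mathcal R$ and each proper subspace $U\subset V$ containing $x$, it contains a quotient $u_{\Psi,x}$ such that $\operatorname{div}\Psi$ has no component $\mathbb D_y$ with $y\in U$.

**Theorem 4.4.** *For every generic disc $c$, there is a complete set $\mathcal U$ such that $u\circ c$ is nonconstant for all $u\in\mathcal U$.*

*Proof.* Fix a nonzero prime $\mathfrak l$ of $\mathcal O$ and a basis $\mu_1,\dots,\mu_{n+2}$ of $L/\mathfrak lL$. The closure $\overline{\mathcal R}$ of $\mathcal R$ in the completion $L_{\mathfrak l}$ is compact, and $Q$ has no zero on it. Fix an index $i$ and a vector $\xi\in\overline{\mathcal R}$.

We first find a vector $y\in L$ in the class $\mu_i$ and a point $t$ such that
$$y\in V_{c(t)},\qquad s_\xi y\notin V_{c(t)}\otimes_F F_{\mathfrak l}.\tag{3}$$

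Write $\xi=\sum a_je_j$, with nonzero $e_j\in V$ and with $a_j\in F_{\mathfrak l}$ linearly independent over $F$. Any subspace $U\subset V$ with $\xi\in U\otimes F_{\mathfrak l}$ contains $e_1$. Since $c$ is generic, there is a smaller disc $T$ on which $\langle e_1,c\rangle$ has no zero. Thus
$$\xi\notin V_{c(t)}\otimes F_{\mathfrak l}\qquad\text{for all }t\in T.\tag{4}$$

Let $\Omega\subset V\otimes_F\mathbb R$ be the set of vectors orthogonal to $c(t)$ for some $t\in T$. It is stable under scaling, and we claim that it has nonempty interior. Choose $t_0\in T$. Suppose that every real vector orthogonal to $c(t_0)$ were orthogonal to all $c(t)$. Then $c$ would take values among the two isotropic lines in the span of $c(t_0)$ and its conjugate, and would be constant. So for some real $y_0$, the function $\langle y_0,c\rangle$ has an isolated zero at $t_0$. By Rouché's theorem, $\Omega$ contains a neighborhood of $y_0$.

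By weak approximation, there is a $y\in V\cap\Omega$ which lies in $L_{\mathfrak l}$, reduces to $\mu_i$, and satisfies $\langle y,\xi\rangle\ne0$. After multiplying by a suitable element of $1+\mathfrak l$, we have $y\in L$. Choose $t\in T$ with $y\in V_{c(t)}$. The vector $y-s_\xi y$ is a nonzero multiple of $\xi$, so (4) gives (3).

The second condition in (3) is open in $(\xi,y)$. Hence there are a neighborhood $\mathcal N$ of $\xi$ in $\overline{\mathcal R}$ and a coset $\kappa=y+\mathfrak l^kL$, with $k\ge1$, such that
$$s_x\kappa\cap V_{c(t)}=\emptyset\qquad\text{for all }x\in\mathcal R\cap\mathcal N .$$
Let $\Psi$ be the unit that Lemma 3.4 provides for $\kappa$ and $t$. For $x\in\mathcal R\cap\mathcal N$, the divisor of $\Psi\circ s_x$ misses $c(t)$. So the pullback of $\Psi/(\Psi\circ s_x)$ under $c$ has a zero or a pole at $t$, and is nonconstant.

For each $i$, finitely many of the neighborhoods $\mathcal N$ cover $\overline{\mathcal R}$. We obtain a finite list of units $\Psi$. Now let $x\in\mathcal R$, and let $U\ni x$ be a proper subspace. The image of $U\cap L$ in $L/\mathfrak lL$ is a proper subspace, so it misses some $\mu_i$. Take the unit $\Psi$ belonging to this $i$ and to a neighborhood containing $x$. Its coset $\kappa$ is disjoint from $U$, so $u_{\Psi,x}$ is defined and has the property required in 4.3. By Lemma 4.2, these quotients form a finite set. ∎

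**Theorem 4.5.** *Let $\mathcal U$ be complete, and let $X'\to X$ be a covering between levels on which all $u\in\mathcal U$ are defined. Then every regular function $f$ on $X\setminus Z(\mathcal R)$, defined over $\overline{\mathbb Q}$, is integral over the ring*
$$A=\overline{\mathbb Q}\Bigl[\frac1{u-1}\ \Big|\ u\in\mathcal U\Bigr]\subset\overline{\mathbb Q}(X').$$

*Proof.* It suffices to show that $f$ lies in every valuation ring $R\supset A$ of $\overline{\mathbb Q}(X')$. Let $\eta$ be the center of $R$ on $X'^*$. If $\eta$ is outside the closure of the preimage of $Z(\mathcal R)$, then $f$ is regular at $\eta$ by 2.3, and so $f\in R$.

Suppose instead that $\eta$ lies in the closure $Y$ of the image of $\mathbb D_x$, for some $x\in\mathcal R$. Choose a closed point $P'$ in the closure of $\eta$. By 2.3 it has a representative $p\in\mathbb D^*$ with $x\in V_p$. Apply Definition 4.3 with $U=V_p$, and let $u=u_{\Psi,x}$ be the resulting quotient.

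Since $x\in V_p$, the reflection $s_x$ preserves $V_p$. Hence neither $\operatorname{div}\Psi$ nor $\operatorname{div}(\Psi\circ s_x)$ has a component $\mathbb D_y$ with $y\in V_p$. The divisor of $u$ is invariant under the level of $X'$. By 2.3, its closure in $X'^*$ therefore misses $P'$.

Thus $u$ is regular at $P'$, and hence at $\eta$. It equals $1$ along $Y$, so $u-1$ lies in the maximal ideal of $R$. This contradicts $(u-1)^{-1}\in R$. ∎

## 5. The height inequality

**Theorem 5.1.** *Let $n\ge3$ and let $\mathcal U$ be complete. Let $Z\subset X$ be a closed subset containing $Z(\mathcal R)$ and the images of the divisors of all $u\in\mathcal U$. Then the height inequality holds for $(X,Z)$ on the set of points having a representative $z\in\mathbb D$ with $u(z)\ne1$ for all $u\in\mathcal U$.*

*Proof.* Fix a model. Below, $C$ denotes varying constants independent of $P$, $K$ and $S$, and $B=B(K,S)$. Let $P$ be a point of the model with such a representative $z$. Let $P'$ be the image of $z$ in the covering $X'$ of Theorem 4.5.

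Apply Lemma A.3 to $X'$ and the functions $f_j$ and $u^{\pm1}$. It gives a pair $(K',S')$ with $B(K',S')\le B^C$. We may assume that $K'$ contains the coefficients of fixed integral equations for the $f_j$ over $A$. Put $\delta'=[K':\mathbb Q]$. For a suitable $H=C(1+i_S(P))\geq1$, the lemma gives
$$\frac1{\delta'}\sum_{v\notin S'}\log^+\max_j|f_j(P)|_v\le H,\qquad \frac1{\delta'}\sum_{v\notin S'}\bigl|\log|u(P')|_v\bigr|\le H.\tag{5}$$

Evaluating the integral equations at $P'$ gives, at every place $v$,
$$\log^+\max_j|f_j(P)|_v\le c_v+C\sum_{u\in\mathcal U}\log^+\frac1{|1-u(P')|_v}.\tag{6}$$
Here the numbers $c_v\ge0$ come from the fixed coefficients and satisfy $\sum_vc_v\le C\delta'$.

Each $u$ is regular on the complement of the preimage of $Z$. On a finite open cover of that complement, it is a quotient of two homogeneous polynomials in projective coordinates. Hence $h(u(P'))\le Ch(P)$. By (5) and Lemma A.2, for $v\in S'$,
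$$\log^+\frac1{|1-u(P')|_v}\le B^CH\log\Bigl(2+\frac{Ch(P)}H\Bigr).$$

Now compute $h(P)$ by (2), using (5) outside $S'$ and (6) inside $S'$. Since $\#S'\le B^C$, the ratio $\rho=h(P)/H$ satisfies
$$\rho\le B^C\log(2+C\rho).$$
As $B\ge2$, this implies $\rho\le B^C$ with a larger $C$, which is (1). ∎

**5.2.** *Proof of Theorem 1.1 for $n\ge3$.* We show that for every closed subvariety $W\subset X$ over $\overline{\mathbb Q}$, there is an $M$ such that the height inequality holds for $(X,Z_M)$ on $W$. We use induction on $\dim W$. Every special divisor lies in some $Z_M$. By Lemma 2.5, we may therefore assume that $W$ is irreducible, has positive dimension, and lies in no special divisor.

There are only countably many special divisors, so some smooth complex point of $W$ lies on none of them. A small nonconstant disc in $W$ through this point lifts to a generic disc $c$ in $\mathbb D$. Let $\mathcal U$ be given by Theorem 4.4. Choose $M$ so large that $Z_M$ satisfies the hypothesis of Theorem 5.1.

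Let $W'\subset X'$ be an irreducible component of the preimage of $W$ which contains the image of $c$. It surjects onto $W$, and no $u\in\mathcal U$ is identically $1$ on it. So the points of $W'$ at which some $u$ equals $1$ map into a closed subset $W_1\subset W$ of smaller dimension, defined over $\overline{\mathbb Q}$.

Theorem 5.1 gives the inequality on $W\setminus W_1$. After increasing $M$, the induction hypothesis gives it on $W_1$. Taking $W=X$ proves the theorem. We may choose one $M$ for both choices of the component $\mathbb D$. ∎

**5.3.** *Proof of Theorem 1.1 for $n\le2$.* It suffices to pass from dimension $n+1$ to dimension $n$. Put $L_1=L\perp\mathcal Oy_0$ with $Q(y_0)=1$, and $V_1=L_1\otimes F$. Suppose that the theorem holds for $L_1$ with the number $M_1$.

Consider the vectors $y\in V_1$ with $Q(y)=1$ that are proportional to a vector defining $Z_{M_1}$. They have bounded denominators, because only finitely many norms occur in $Z_{M_1}$. On the other hand, the quadric $Q(y)=1$ is rational, so it satisfies weak approximation. It is unbounded at any prime where $V_1$ is isotropic. Hence some $y$ of norm $1$ is proportional to none of the vectors defining $Z_{M_1}$.

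By Witt's theorem, $y^\perp\cong V$. At a sufficiently small level, this embedding induces a morphism $X\to X_1$. Every vector defining $Z_{M_1}$ has a nonzero projection to $V$, and these projections have bounded denominators. The projection does not increase the norm at any real place. So the preimage of $Z_{M_1}$ lies in some $Z_M$, and Lemma 2.5 applies. ∎

## 6. Uniformity in the lattice

*Proof of Theorem 1.2.* Fix $r\equiv2\pmod 8$ with $r>2n+2$. By [Ni, Corollary 1.12.3], every even lattice of signature $(n,2)$ embeds into the even unimodular lattice $\mathrm{II}_{r,2}$.

For $j=r,r-1,\dots,n$, we define finite sets $\mathcal L_j$ of lattices of signature $(j,2)$, and numbers $M_j$. Start with $\mathcal L_r=\{\mathrm{II}_{r,2}\}$. Given $\mathcal L_j$, choose $M_j$ so that Theorem 1.1 holds with $M_j$ for all its members. If $j>n$, let $\mathcal L_{j-1}$ be a set of representatives for the isometry classes of the lattices
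$$\Lambda\cap x^\perp,\qquad \Lambda\in\mathcal L_j,\quad x\in\Lambda^*,\quad 0<Q(x)\le M_j .$$
This set is finite, because these vectors $x$ form finitely many orbits. Put $M=\max_jM_j$. It depends only on $n$.

Given $L$, let $j\ge n$ be minimal such that $L$ embeds into some $\Lambda\in\mathcal L_j$. Let $x\in\Lambda^*$ satisfy $0<Q(x)\le M_j$. Then $x$ is not orthogonal to $L$: this follows from minimality if $j>n$, and from equality of ranks if $j=n$. So its projection $x'$ to $L\otimes\mathbb Q$ is a nonzero vector of $L^*$.

The complement of $L$ in $\Lambda$ is positive definite, so $Q(x')\le Q(x)\le M$. Thus the divisor $Z_{M_j}$ for $\Lambda$ pulls back into the divisor $Z_M$ for $L$. Lemma 2.5 finishes the proof. ∎

## 7. Applications to K3 surfaces

**7.1.** Let $(Y,\mathcal H)$ be a K3 surface with a primitive polarization of degree $2d$. For a line bundle $\mathcal E$ on $Y$, put
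$$Q(\mathcal E):=\frac{(\mathcal E\cdot\mathcal H)^2}{4d}-\frac{\mathcal E^2}2 .$$
By the Hodge index theorem, this number is positive unless $\mathcal E$ is proportional to $\mathcal H$.

Consider the locus in characteristic zero where some line bundle satisfies $0<Q(\mathcal E)\le M$. Let $\mathcal Z_M$ be its Zariski closure in the moduli stack over $\mathbb Z$. Take a polarized K3 surface $Y$ over $\mathcal O_{K,S}$ whose generic fibre is not in $\mathcal Z_M$. Define $i_S(Y)$ from $\mathcal Z_M$ as in 2.4, and let $h(Y)$ be the height of its period point.

**Theorem 7.2.** *There is an absolute constant $M$ with the following property. For every $d$, there is a constant $C_d$ such that every surface as in 7.1 satisfies*
$$h(Y)\le B(K,S)^{C_d}\,\bigl(1+i_S(Y)\bigr).$$

*Proof.* Equip the primitive cohomology with the form $x\mapsto-\frac12x^2$. It becomes the lattice
$$L_d=\mathrm{II}_{18,2}\perp\mathbb Zw,\qquad Q(w)=d .$$
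The projection from the full cohomology lattice to $L_d^*$ is surjective. By the Lefschetz theorem on $(1,1)$-classes, the complex fibre of $\mathcal Z_M$ is therefore the locus where the period point lies in $Z_M$.

After inverting a suitable integer, level structures give a finite étale covering of the moduli stack by a scheme. The period map identifies its geometric components with open subsets of varieties $X_\Gamma$ for $L_d$, and it is defined over $\overline{\mathbb Q}$ [Ri, MP]. Over a fixed number field, each component gives a model in the sense of 2.4.

As in Lemma A.3, the surface $Y$ lifts to a point of one of these models. In this step $B(K,S)$ is replaced by at most a fixed power, and $i_S$ does not increase. Now apply Theorem 1.2 with $n=19$. ∎

**Corollary 7.3.** *Let $Y$ be a primitively polarized K3 surface of degree $2d$ over $\mathcal O_{K,S}$. Suppose that no geometric fibre has a line bundle with $0<Q(\mathcal E)\le M$. Then*
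$$h(Y)\le\bigl(2|\Delta_K|N_S\bigr)^{C},$$
*where $C$ depends only on $d$ and $[K:\mathbb Q]$.*

*Proof.* Line bundles specialize, so every geometric point of $\mathcal Z_M$ carries a line bundle of the excluded kind. Hence $i_S(Y)=0$. If $S$ has $t$ finite places, then $N_S\ge\lfloor t/[K:\mathbb Q]\rfloor!$. So for fields of bounded degree, $(2s)^s$ is at most a fixed power of $2N_S$. ∎

**Remark 7.4.** For $n=1$, Theorem 1.1 gives a height bound for integral points on any Shimura curve over a totally real field, after removing finitely many CM points. The theorem also holds for the Shimura variety of a Hermitian space of signature $(n,1)$ at one place and definite at the others. Indeed, the underlying quadratic space has signature $(2n,2)$, and its special divisors restrict to the unitary ones. So the argument of Lemma 2.5 (3) applies.

## 8. The example $\mathrm{II}_{26,2}$

**8.1.** Put $\Lambda=\mathrm{II}_{26,2}=\mathrm{II}_{18,2}\perp E_8$, and let $\mathcal R$ be the set of vectors with $Q(x)=1$. Their reflections preserve $\Lambda$.

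We use Theorem 3.2 in its vector-valued form [Bo2, McG], which specifies the level of the generating series. For $\kappa=\Lambda$, the series has weight $14$ and level one. It is therefore proportional to $1-24q-\cdots$. Hence $Z(1,\Lambda)=24\,\omega$ in $\operatorname{Pic}\otimes\mathbb Q$, and $\mathcal R$ supports $\omega$.

Let $\mu\in\Lambda/2\Lambda$ be a class with $Q(\mu)$ odd. The theorem, applied to the lattice $(2\Lambda,\frac12Q)$, shows that
$$\sum_{m\text{ odd}}\lambda\bigl(Z(m,\mu)\bigr)\,q^{m/2}$$
has weight $14$ for $\Gamma(2)$. A nonzero form of this kind vanishes to order at most $7$ in $q^{1/2}$. So there is a unit $\Psi_\mu$ with
$$\operatorname{div}\Psi_\mu=b_9Z(9,\mu)+b_7Z(7,\mu)+b_5Z(5,\mu)+b_3Z(3,\mu)+b_1Z(1,\mu),\qquad b_9\ne0 .$$

**Theorem 8.2.** *For all sufficiently large $d$, Theorem 7.2 and Corollary 7.3 hold with $M=9$ for the surfaces whose generic fibre lies outside a proper Zariski closed subset of the moduli space. This subset is independent of $K$ and $S$.*

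*Proof.* The lattice $E_8$ has $240\sigma_3(d)$ vectors with $Q=d$, and a fixed rational hyperplane contains $O(d^{5/2+\varepsilon})$ of them. So for large $d$ there is a $w\in E_8$ with $Q(w)=d$ that is orthogonal to no nonzero vector of $E_8$ of norm at most $9$. This embeds $L_d$ into $\Lambda$. As in section 6, the divisor $Z_9$ for $\Lambda$ pulls back into the divisor $Z_9$ for $L_d$.

Let $x\in\mathcal R$, and let $U\ni x$ be a proper subspace. Choose a nonzero linear form $\ell$ on $\Lambda/2\Lambda$ that vanishes on $U\cap\Lambda$. The conditions $\ell(\mu)=\langle\mu,x\rangle=1$ define a nonempty affine subspace of codimension at most $2$. On it, $Q$ is a nonzero polynomial function of degree $2$. So $Q$ takes the value $1$ on at least a quarter of its points, that is, on at least $2^{24}$ classes. We can therefore choose such a class $\mu=\mu_1+\mu_2$ whose component $\mu_1$ in $\mathrm{II}_{18,2}/2\,\mathrm{II}_{18,2}$ is nonzero.

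The class $\mu$ is disjoint from $U$, and $s_x\mu=\mu+x\ne\mu$. We claim that $u=u_{\Psi_\mu,x}$ is nonconstant on the domain of $L_d$.

Represent $\mu_2$ by $y_2\in E_8$ with $Q(y_2)\le2$. By Eichler's criterion, a primitive representative of $\mu_1$ has the form $e+kf$ in some hyperbolic plane. Changing $k$ by an even integer gives a primitive representative $y_1$ with $Q(y_1)=9-Q(y_2)\ge7$. Put $y=y_1+y_2$. Then $y\in\mu$ and $Q(y)=9$, and $\mathbb D_y$ cuts out a divisor in the domain of $L_d$.

Suppose that $y'=y_1'+y_2'\in\Lambda$ has $Q(y')\le9$ and cuts out the same divisor. Then the projection of $y'$ to $L_d\otimes\mathbb Q$ is $a$ times that of $y$, with $a\neq0$. In particular $y_1'=ay_1$, so $a\in\mathbb Z$. From $7a^2\le9$ we get $a=\pm1$. It follows that $Q(y_2')\le2$. The vector $y_2'-ay_2$ is orthogonal to $w$ and has norm at most $8$, so it is zero. Hence $y'=\pm y$.

Neither of $\pm y$ lies in $s_x\mu$. So the restriction of $u$ has order $2b_9\ne0$ along this divisor, which proves the claim.

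By Lemma 4.2, the quotients $u$ obtained in this way form a finite set, and this set is complete. Their divisors lie in $Z_9$. Each restricts to a nonconstant rational function on a finite covering of the moduli space. So the loci $u=1$ map into a proper closed subset of the moduli space. Outside it, Theorem 5.1 and Lemma 2.5 give the height inequality, and we conclude as in section 7. ∎

## Appendix A. Some facts about $S$-units and coverings

**A.1.** Put $\delta=[K:\mathbb Q]\le2s$ and $B=B(K,S)$. Absolute values are normalized so that the product formula holds and $h(\beta)=\frac1\delta\sum_v\log^+|\beta|_v$. The letter $c$ denotes effectively computable absolute constants.

The class number, the regulator and the $S$-regulator of $K$ are at most $B^c$. Modulo torsion, the $S$-units have a basis whose product of heights is at most $B^c$ [EG, §§1.5, 1.8, 4.3]. With these estimates, two results of [EG] take the following form. The second rests on the bounds of Matveev and Yu for linear forms in logarithms.

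**(a)** [EG, Proposition 4.3.12] Every nonzero $\alpha\in\mathcal O_{K,S}$ has a multiple by an $S$-unit whose height is at most $\frac1\delta\log\#(\mathcal O_{K,S}/\alpha)+B^c$.

**(b)** [EG, Theorem 4.2.1] Let $\alpha\in K^*$, and let $\varepsilon$ be an $S$-unit with $\alpha\varepsilon\ne1$. Put $H_0=\max(1,h(\alpha))$. Then for $v\in S$,
$$-\log|1-\alpha\varepsilon|_v\le B^cH_0\log\bigl(2+h(\varepsilon)/H_0\bigr).$$
If the group of $S$-units is finite, this is Liouville's inequality.

**Lemma A.2.** *Let $\beta\in K\setminus\{0,1\}$. Let $H\ge1$ satisfy $\frac1\delta\sum_{v\notin S}\bigl|\log|\beta|_v\bigr|\le H$. Then for $v\in S$,*
$$-\log|1-\beta|_v\le B^cH\log\bigl(2+h(\beta)/H\bigr).$$

*Proof.* Let $\mathfrak b\subset\mathcal O_K$ be the part prime to $S$ of the denominator of $\beta$. By Minkowski's theorem, it contains an element $b\ne0$ of norm at most $|\Delta_K|^{1/2}N\mathfrak b$ in absolute value. Apply (a) to the $S$-integers $b$ and $b\beta$. This gives $\beta=\alpha\varepsilon$, with $\varepsilon$ an $S$-unit and $h(\alpha)\le B^cH$.

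Now apply (b). We have $h(\varepsilon)\le h(\beta)+B^cH$, and the function $t\mapsto t\log(2+a/t)$ is increasing for $a\ge0$. The stated bound follows. ∎

The next lemma is a form of the Chevalley–Weil theorem.

**Lemma A.3.** *Let $\pi:X'\to X$ be finite étale, and put $Z'=\pi^{-1}(Z)$. Let $g_1,\dots,g_r$ be regular functions on $X'\setminus Z'$ defined over $\overline{\mathbb Q}$, and let $k_0$ be a number field. For every model of $(X,Z)$, there are a model of $(X',Z')$ and a constant $C$ with the following property.*

*Let $P$ be a point over $(K,S)$. Then each point of $X'$ above $\phi(P)$ comes from a point $P'$ over a pair $(K',S')$, where $K'$ contains $k_0$ and all $g_j(P')$, and*
$$B(K',S')\le B(K,S)^C,\qquad i_{S'}(P')\le i_S(P),\qquad \frac{1}{[K':\mathbb Q]}\sum_{v\notin S'}\log^+|g_j(P')|_v\le C\,i_S(P).$$

*Proof.* Pull the covering and the functions back to $\mathcal Y_{\overline{\mathbb Q}}$. They descend to a number field $k'\supset kk_0$, and spread out over $\mathcal O_{k'}[1/b]$ for an integer $b$ divisible by $\Delta_{k'}$. We obtain a finite étale morphism $\mathcal Y'\to\mathcal Y[1/b]$, of degree at most $e$, say. The $g_j$ are regular outside the preimage $\mathcal Z'$ of $\mathcal Z$.

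Every lift of $P$ is defined over an extension $K'/K$ of degree at most $e$ that is unramified outside $S$ and $b$. It is integral outside the set $S'$ of places above $S$ and $b$. The different of $K'/K$ divides $e!\,b\prod_{\mathfrak p\in S}\mathfrak p$. Moreover, $\#S'\le Cs$ and $N_{S'}\le(b^\delta N_S)^e$. Since $\delta\le2s$, these estimates give the first inequality. The second is immediate.

Cover $\mathcal Y'$ by finitely many affine open sets, and on each choose generators $t$ of the ideal of $\mathcal Z'$. For some fixed $N$, every $t^Ng_j$ extends to a regular function on its open set. At $v\notin S'$, take a generator of least valuation at $P'$. It shows that the pole order of $g_j(P')$ is at most $N$ times the intersection multiplicity of $P'$ with $\mathcal Z'$. Summing over $v$ gives the third inequality. ∎
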